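\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\rul}{\operatorname{irr}_{\mathrm{rul}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}

\title{Hypersurfaces that have no maps of small degree\\ to ruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a very general complex hypersurface of degree $d$ has degree of
irrationality at least $d-100$, whatever its dimension $n$. Projection from a
point gives the upper bound $d-1$. For $n\geq 3d$, every dominant generically
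finite rational map from such a hypersurface to a ruled variety has degree at
least $d-25$. The proof breaks the hypersurface into two components and studies
their intersection, first by reduction to positive characteristic and then by
means of a cyclic group action.

\noindent{\it Keywords}: degree of irrationality, Fano hypersurfaces, ruled
varieties, specialization, $R$-equivalence.
\end{abstract}

\section{Introduction}

The degree of irrationality $\irr(X)$ of a variety $X$ of dimension $n$ is the
least degree of a dominant rational map $X\dto\PP^n$. Allowing any target
$V\times\PP^1$ with $\dim V=n-1$ gives an invariant $\rul(X)\leq\irr(X)$. A
smooth hypersurface $X\subset\PP^{n+1}_\CC$ of degree $d\geq2$ has
$\irr(X)\leq d-1$.

Bastianelli, Cortini and De Poi \cite{BCD} proved that $\irr(X)\geq d-n$ for
smooth hypersurfaces of general type. Bastianelli, De Poi, Ein, Lazarsfeld and
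Ullery \cite[Theorem C]{BDELU} proved that $\irr(X)=d-1$ if $X$ is very general
and $d\geq 2n+1$. Both results rest on the positivity of the canonical bundle.

Chen and Stapleton \cite{CS} reached Fano hypersurfaces through Koll\'ar's
degeneration to inseparable covers \cite{K95}. Fiammengo \cite{F} sharpened their
bound to
\[
\rul(X)\geq\max_{p\leq d\ \mathrm{prime}}\min\{p,\ (p+1)\lfloor d/p\rfloor-n\}
\]
for $X$ very general and $n\geq 3$. In the Fano range the right side is at most
$\sqrt d+1$, and it gives no information when $d<2n/3$. After the work of
Schreieder \cite{Sch}, Hotchkiss \cite{H}, and B\"ohning, von Bothmer, Pirutka
and Zhang \cite{BBPZ}, very general hypersurfaces of degree at least $4$ are known
to be stably irrational in all dimensions, so that $\irr(X)\geq 2$.

We determine $\irr(X)$ up to an absolute additive constant, in all degrees and
dimensions (Theorem \ref{main}):

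\begin{theo}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d\geq2$ and
dimension $n\geq1$. Then
\[
d-100\leq\irr(X)\leq d-1 .
\]
Moreover $\rul(X)\geq d-100$ if $n\geq d/2$, and $\rul(X)\geq d-25$ if $n\geq 3d$.
\end{theo}

In particular $\irr(X)/d$ tends to $1$ as $d\to\infty$, uniformly in $n$. We do
not determine the exact value of $\irr(X)$.

Let a map of degree $\delta$ from $X$ to a ruled variety be given, and let $X$
degenerate to a union $X_1\cup X_2$ of hypersurfaces of degrees $d_1,d_2$. The map
has a local degree $\delta_i$ along $X_i$. If neither $d_i$ is too small, we show
that $\delta_1+\delta_2\leq\delta$, and that $\delta_i\geq d_i-1$ for at least one
$i$. So one component carries almost all of the difference $d-\delta$. We then
move hyperplanes from this component to the other one, until its degree is too
small to do so.

The inequality $\delta_1+\delta_2\leq\delta$ is modelled on admissible covers of
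nodal curves \cite{HM}. Reducible degenerations were applied to measures of
irrationality by Chen, Church and Zhao \cite{CCZ}. The use of inseparability after
reduction modulo $p$ goes back to \cite{K95}; our Lemma \ref{charp} is close to
the incompressibility results for quasilinear hypersurfaces of Scully \cite{Scu}.
In Proposition \ref{rigid1} the degrees stay bounded because the equations of a
nonlinear base serve as fibre coordinates, a device that is used in \cite{BBPZ}.
Lemma \ref{cyclic} is an argument in the manner of Smith theory.

\section{Rigid divisors and reducible degenerations}

Hypersurfaces are called \emph{generic} if their coefficients, taken together, are
algebraically independent over $\QQ$. Throughout, $\mathcal O$ denotes a discrete
valuation ring with uniformizer $\pi$ and with algebraically closed residue field
of characteristic zero. To specialize a finite amount of data, we descend it to a
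finitely generated field, choose a discrete valuation with the required centre, and
enlarge the valuation ring to such a ring $\mathcal O$.

A \emph{chain} over a field $L$ in a scheme $P$ is a finite sequence of morphisms
$c_j:\PP^1_L\to P$ with $c_j(\infty)=c_{j+1}(0)$. Its \emph{nodes} are the points
$c_j(0)$ and $c_j(\infty)$. Two $L$-points joined by a chain are
\emph{$R$-equivalent}. We write $\eta_Z$ for the generic point of $Z$. We use
three standard facts.

\begin{itemize}
\item[(A)] On a projective scheme over a discrete valuation ring, $R$-equivalent
points of the generic fibre specialize to $R$-equivalent points \cite{K04,Ma}.

\item[(B)] Let $A$ be an excellent local $\mathcal O$-algebra of dimension two with
residue field $L$, and let $C,C'$ be regular curves in $\Spec A$. Suppose either
that $A$ is regular and $C,C'$ are transversal, or that
$\widehat A\simeq L[[\pi,x,y]]/(xy-\pi^s)$ and $C,C'$ are the components of
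$\pi=0$. A rational map from $\Spec A$ to a projective $\mathcal O$-scheme becomes
a morphism on a resolution in which the strict transforms of $C$ and $C'$ are
joined by a chain, possibly empty, of exceptional curves $\PP^1_L$. Indeed, such a
chain exists on the minimal resolution, and persists when closed points are blown
up.

\item[(C)] Let $w$ be a discrete valuation of a field $M$. Let $u$ be an extension
of $w$ to $M(s)$ with transcendental residue extension. By Zariski's lemma
\cite[Lemma 2.22]{K13}, if one starts from $\PP^1_{\mathcal O_w}$ and blows up the
successive centres of $u$, then after finitely many steps the centre is a component
$D$ of the special fibre. At the first such step, $D\simeq\PP^1_\kappa$ with
$\kappa$ finite over the residue field of $w$, and $D$ meets the other components
only at $\kappa$-rational points.
\end{itemize}

Let $Y$ be a projective variety over an algebraically closed field $k$ of
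characteristic zero, and put $L=k(Y)$. The $L$-points of the symmetric power
$Y^{(e)}$ are the effective zero-cycles of degree $e$ on $Y_L$. Let $\Delta$ be the
point of $Y_L$ given by the diagonal. Suppose that $Y$ is birationally identified
with a prime divisor on each of two varieties $X_1,X_2$, not contained in their
singular loci. Every rational map from $X_i$ to a projective scheme then restricts
to $Y$.

\begin{defi}
A cycle $z\in Y^{(e)}(L)$ is \emph{negligible} if none of its points lies over
$\eta_Y$, or if it is the restriction of a rational map $X_i\dto Y^{(e)}$ for some
$i$. The triple $(Y;X_1,X_2)$ is \emph{$\delta$-rigid} if, for every
$e\leq\delta$, no cycle in $Y^{(e)}(L)$ that contains $\Delta$ is $R$-equivalent to
a negligible one.
\end{defi}

A cycle defined over a subfield of $L$ of transcendence degree less than $\dim Y$
over $k$ is negligible.

In the rest of this section, $\mathcal O$ has fraction field $K$ and residue field
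$k$, and $\mathcal X\subset\PP^{n+1}_{\mathcal O}$ is a flat family of
hypersurfaces with smooth generic fibre $X$. We fix a dominant rational map
$f:X\dto V\times\PP^1$ of degree $\delta$ over $K$, and put $F=K(V)(s)$. A
component $X_i$ of multiplicity one of $\mathcal X_k$ defines a valuation $v_i$ of
$K(X)$. Its \emph{local degree} $\delta_i$ is the product of the ramification index
and the residue degree of $v_i$ over $F$.

\begin{lem}\label{disc}
Let $X_2$ be a component of multiplicity one of $\mathcal X_k$, and let
$(Y;X_1,X_2)$ be a $\delta$-rigid triple, where $X_1$ need not lie in
$\mathcal X_k$. There exist a projective $\mathcal O$-model $P$ of $F$, a ruled
component $D$ of $P_k$ and a prime divisor $E\subset D$ with the following
properties.
\begin{itemize}
\item[(i)] The map $f$ induces a dominant map $f_2:X_2\dto D$ sending $\eta_Y$ to
$\eta_E$. Both $P$ and $D$ are regular at $\eta_E$, and no other component of
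$P_k$ contains $E$.
\item[(ii)] Consider a chain over $L$ in $P_k$ that starts at $f_2|_Y$ and has no
curve dominating $D$. Then the chain lies in $E$ and its nodes lie over $\eta_E$.
If it ends at $\psi|_Y$ for a rational map $\psi:X_1\dto P_k$, then $\psi$
dominates $D$.
\end{itemize}
\end{lem}

\begin{proof}
Let $u$ and $w$ be the restrictions of $v_2$ to $F$ and to $K(V)$. The residue
field of $u$ has index at most $\delta$ in $k(X_2)$. Hence the residue fields of
$u$ and $w$ have transcendence degrees $n$ and $n-1$ over $k$. By Zariski's lemma,
$\mathcal O_w$ is essentially of finite type over $\mathcal O$. By (C), $u$
corresponds to a curve $\PP^1_\kappa$ on a regular surface over $\mathcal O_w$.

Restrict $\operatorname{ord}_Y$ from $k(X_2)$ to the function field of
$\PP^1_\kappa$, and call the residue field $k(E)$. The inclusion $k(E)\subset L$
gives a map $\varphi:Y\dto E$ of degree $e\leq\delta$. Taking fibres gives a map
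$\varphi^t:E\dto Y^{(e)}$, and the cycle $z=\varphi^t\circ\varphi$ contains
$\Delta$.

Suppose that $\operatorname{ord}_Y$ is nontrivial on $\kappa$. Then
$k(E)=\kappa'(s')$ by (C). Moving $s'$ to $0$ shows that $z$ is $R$-equivalent to a
cycle defined over $\kappa'$, against rigidity. So $E$ is a closed point of
$\PP^1_\kappa$. If it were $\kappa$-rational, the inclusion
$k(E)=\kappa\subset k(X_2)$ would extend $z$ to $X_2$, against rigidity. Hence $E$
lies on no other component of the special fibre of the surface. Let $P$ be a
projective model having the local ring of the surface at $E$ among its local rings.
This proves (i).

For (ii), the only generizations of $\eta_E$ in $P_k$ are $\eta_E$ and $\eta_D$.
So the generic point of the first curve of the chain maps to $\eta_E$, and this
curve lifts to the closure $E'\subset E\times Y^{(e)}$ of the graph of
$\varphi^t$. Its end point gives a cycle $R$-equivalent to $z$. This cycle is not
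negligible, so the end point lies over the generic point of $E'$, hence over
$\eta_E$. We repeat the argument along the chain. Finally, if $\psi$ did not
dominate $D$, it would send $\eta_{X_1}$ to $\eta_E$. Then $z$ would be
$R$-equivalent to the negligible cycle $(\varphi^t\circ\psi)|_Y$.
\end{proof}

\begin{prop}\label{link}
Let $X_1,X_2$ be smooth components of multiplicity one of $\mathcal X_k$. Suppose
that they meet transversally along a variety $Y$ contained in no other component,
and that $(Y;X_1,X_2)$ is $\delta$-rigid. With the notation of Lemma \ref{disc}:
\begin{itemize}
\item[(i)] $f$ induces dominant maps $f_i:X_i\dto D$ with $\deg f_i\leq\delta_i$,
and $\delta_1+\delta_2\leq\delta$;
\item[(ii)] $f_1|_Y$ and $f_2|_Y$ are joined by a chain in $E$ whose nodes lie over
$\eta_E$.
\end{itemize}
\end{prop}

\begin{proof}
Let $f_1:X_1\dto P_k$ be the map induced by $f$. Fact (B) for
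$\mathcal O_{\mathcal X,\eta_Y}$ gives a chain in $P_k$ from $f_2|_Y$ to $f_1|_Y$.

Suppose that some curve of this chain dominates $D$, and let $c$ be the first one.
It defines a valuation of $K(X)$ above $u$, with residue field $L(t)$. Thus
$c:Y\times\PP^1\dto D$ has degree $e\leq\delta$. Taking fibres and projecting to
$Y$ gives a map $\nu:D\dto Y^{(e)}$, which is defined at $\eta_E$. The generic
member of the family $\nu\circ c:\PP^1_L\to Y^{(e)}$ contains $\Delta$, so every
member does. By Lemma \ref{disc}(ii), we may compose the part of the chain before
$c$ with $\nu$. This makes $\nu(c(0))$ $R$-equivalent to the negligible cycle
$(\nu\circ f_2)|_Y$, a contradiction.

So no curve dominates $D$. Lemma \ref{disc}(ii) gives (ii), and shows that $f_1$
dominates $D$. Hence $v_1$ and $v_2$ are distinct extensions of $u$, which gives
(i).
\end{proof}

\section{Intersections of two hypersurfaces and rigidity}

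We construct two kinds of rigid triples. The first comes from diagonal equations
that become inseparable modulo $p$.

\begin{lem}\label{charp}
Let $K$ be a field of characteristic zero, let $N\geq3$, and let
$a_1,\dots,a_N$, $b_1,\dots,b_N\in K$ be algebraically independent over $\QQ$.
Suppose that for every prime $p$ there is a valuation of $K$ of residue
characteristic $p$ for which these $2N$ elements are units with $p$-independent
residues. In $\PP^N_K$ put
\[
W_1:\ y_0^{m_1}+\sum a_jy_j^{m_1}=0,\qquad
W_2:\ y_0^{m_2}+\sum b_jy_j^{m_2}=0,\qquad W=W_1\cap W_2 .
\]
Let $Z$ be one of $W,W_1,W_2$, let $L'/K(Z)$ be a finite extension, and let
$z\in W(L')$. If the closure of the image of $z$ has dimension less than $\dim Z$,
then $m_1m_2$ divides $[L':K(Z)]$.
\end{lem}

\begin{proof}
The three varieties are smooth and geometrically integral by Bertini's theorem.
Fix $p$ and the corresponding valuation, with residue field $\kappa$. Write
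$m_i=q_ir_i$, with $q_i$ a power of $p$ and $r_i$ prime to $p$. Put
$\alpha_j=\bar a_j^{1/q_1}$, $\beta_j=\bar b_j^{1/q_2}$ and
$\kappa'=\kappa(\alpha,\beta)$. Then $[\kappa':\kappa]=(q_1q_2)^N$.

First let $Z=W$. In the chart $y_0=1$, the field $L=K(W)$ has degree $m_1m_2$ over
$L_0=K(y_3,\dots,y_N)$. Give $L_0$ the Gauss valuation, with residue field
$M_0=\kappa(y_3,\dots,y_N)$. The degree of a finite separable extension is the sum
of its local degrees, that is, of the degrees between henselizations. So we can
extend the valuation to $L$ in such a way that the local degree is not divisible by
$pq_1q_2$. The elements $y_1,y_2$ are integral, because the forms
$\bar a_1y_1^{m_1}+\bar a_2y_2^{m_1}$ and $\bar b_1y_1^{m_2}+\bar b_2y_2^{m_2}$
have no common zero.

Take any further extension of the valuation to $L'$, with residue field $M$. The
generic point $y$ of $W$ and the point $z$ reduce to points
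$\bar y,\bar z\in\PP^N(M)$. Over $\kappa$, the first has transcendence degree
$N-2$ and the second has smaller transcendence degree. Hence
$(\bar y_j^{r_1})$ and $(\bar z_j^{r_1})$ are distinct points. Taking $q_1$-th
roots in the first equation gives two independent linear relations
\[
\bar y_0^{r_1}+\sum\alpha_j\bar y_j^{r_1}=0,\qquad
\bar z_0^{r_1}+\sum\alpha_j\bar z_j^{r_1}=0 .
\]
So $M(\alpha)$ is generated over $M$ by $N-2$ of the $\alpha_j$. The same holds
for $\beta$, and $[M\kappa':M]$ divides $(q_1q_2)^{N-2}$. On the other hand,
$[M\kappa':M_0]$ is divisible by $[M_0\kappa':M_0]=(q_1q_2)^N$. Therefore
$(q_1q_2)^2$ divides $[M:M_0]$, and hence the local degree of $L'/L_0$. Every local
degree of $L'/L$ is thus divisible by $q_1q_2$, and so is their sum $[L':L]$.

For $Z=W_1$, take $L_0=K(y_2,\dots,y_N)$, and choose an extension of the Gauss
valuation to $K(W_1)$ whose local degree is not divisible by $pq_1$. Now $\bar y$
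and $\bar z$ give two independent relations among the $\alpha_j$, and $\bar z$
gives one among the $\beta_j$. So $q_1^2q_2$ divides $[M:M_0]$, and again $q_1q_2$
divides $[L':K(W_1)]$. The case $Z=W_2$ is symmetric. As $p$ was arbitrary, the
lemma follows.
\end{proof}

For integers $g\geq 4$ and $d_1,d_2$, put
\[
N=\lfloor (n+1)/3\rfloor,\qquad m_i=\lfloor (d_i-1)/g\rfloor ,
\]
and consider the conditions
\begin{equation}\label{num}
N\geq3,\qquad 1\leq m_1,m_2\leq N,\qquad \delta<\min\{m_1m_2,\ gN-n\}.
\end{equation}

\begin{prop}\label{rigid1}
Let $X_1,X_2\subset\PP^{n+1}$ be generic hypersurfaces of degrees $d_1,d_2$, and
let $Y=X_1\cap X_2$. If \eqref{num} holds, then $(Y;X_1,X_2)$ is $\delta$-rigid.
\end{prop}

\begin{proof}
Suppose that a cycle $z$ of degree $e\leq\delta$ containing $\Delta$ is
$R$-equivalent to a negligible cycle $z'$.

\emph{1. The degeneration.} Use affine coordinates $x_1,\dots,x_{n+1}$. After
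enlarging the ground field, we can write the equations of $X_1$ and $X_2$ as
\[
\pi^{m_1}+\sum_{j=1}^Nx_jQ_j^{m_1}+\pi^{m_1+1}\Phi_1,\qquad
\pi^{m_2}+\sum_{j=1}^Nx_{N+j}Q_j^{m_2}+\pi^{m_2+1}\Phi_2 .
\]
Here $\deg Q_j=g$, $\deg\Phi_i=d_i$, and $\pi$ and the coefficients of the $Q_j$
and $\Phi_i$ are algebraically independent. Specialize $\pi$ to $0$, keeping these
coefficients generic. (In this proof $\pi$ need not generate the maximal ideal of
$\mathcal O$.) Call the residue field $k$.

Let $B\subset\PP^{n+1}_k$ be the smooth complete intersection $Q_1=\dots=Q_N=0$,
and put $K=k(B)$. We have $\dim B\geq2N$. For every $p$, the variety $B$ reduces to
a generic complete intersection in characteristic $p$, on which
$x_1,\dots,x_{2N}$ are part of a separating transcendence basis. So Lemma
\ref{charp} applies to $K$, with $a_j=x_j$ and $b_j=x_{N+j}$.

A smooth projective variety with canonical bundle $\mathcal O(r)$, $r\geq0$, has
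covering gonality at least $r+2$ \cite[Theorem 1.10]{BDELU}. For $B$ we have
$r+2=gN-n>\delta$. Hence, over any algebraically closed extension of $k$:
\begin{itemize}
\item[$(*)$] a map to $B$ from a curve of gonality at most $\delta$ is constant if
its image contains a point above $\eta_B$.
\end{itemize}

Blow up the ideal of $B$ in $\PP^{n+1}_{\mathcal O}$. Let $\mathcal X_i$ and
$\mathcal Y$ be the closures of $X_i$ and $Y$ in the blow-up. The chart
$Q_j=\pi y_j$ is smooth over $\mathcal O$, and its special fibre is
$(B\cap\mathbb A^{n+1})\times\mathbb A^N$. After division by $\pi^{m_i}$, our
equations reduce in this chart to those of $W_1$ and $W_2$, with $y_0=1$. So
$\mathcal Y_k$ has an open subset $U$, along which $\mathcal Y$ is smooth, with a
morphism $U\to B$ whose generic fibre is $W^\circ=W\cap\{y_0\neq0\}$. In the same
way, $\mathcal X_{i,k}$ has an open subset $U_i$ with generic fibre $W_i^\circ$
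over $B$.

\emph{2. An invariant of $R$-equivalence.} Put $L=K(W)=k(U)$, and let
$\gamma\in B(K)$ be the tautological point. Then $W^\circ\times_KL$ is the fibre of
$U\times_kL$ above $\gamma$. Call a cycle in $\mathcal Y_k^{(e)}(L)$
\emph{anchored} if it has a point in this fibre. By Lemma \ref{charp}, such a point
lies over $\eta_U$.

We claim that $R$-equivalence preserves anchored cycles. Take a family of cycles
over $\PP^1_L$ whose member at $0$ has a point in $W^\circ_L$. Let $C$ be the
normalization of a component of the support of the family through this point. It
has degree at most $\delta$ over $\PP^1_L$. By $(*)$, the map $C\dto B$ is constant
with value $\gamma$. We obtain a morphism $C\to W_L$. A point of $C$ above $\infty$
has degree less than $m_1m_2$ over $L$. By Lemma \ref{charp}, its image lies over
$\eta_W$, so it lies in $W^\circ_L$. This proves the claim.

Specialize $z$ and $z'$ along $\mathcal O_{\mathcal Y,\eta_U}$. The specialization
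of $z$ is anchored. By (A), so is the specialization $z'_0$ of $z'$. In particular
$z'$ has a point above $\eta_Y$. Being negligible, $z'$ is therefore the restriction
of a map $\nu:X_i\dto Y^{(e)}$.

\emph{3. The cycle does not extend.} The map $\nu$ induces
$\nu_0:U_i\dto\mathcal Y_k^{(e)}$. By (B) for $\mathcal O_{\mathcal X_i,\eta_U}$,
the cycle $\nu_0|_U$ is $R$-equivalent to $z'_0$, so it is anchored. Put
$L_i=K(W_i)$. Choose a closed point $\xi$ of the cycle $\nu_0$ over $L_i$ that
specializes to a point of $W_L^\circ$. It lies in $U\times_kL_i$. Its image $\zeta$
in $B\times_kL_i$ specializes to $\gamma$, so it lies over $\eta_B$.

The conjugates of $\zeta$ define a rational map from $U_i$ to a symmetric power of
$B$. Since $\xi$ has degree at most $\delta$, property $(*)$ shows that this map
contracts rational curves through very general points of $U_i$. As $m_i\leq N$, the
variety $W_i$ is Fano, hence rationally connected \cite{KMM}. So the map factors
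through $B$. In other words, $\zeta$ comes from a closed point of $B_K$, and this
point must be $\gamma$. Thus $\xi$ is a point of $W$ of degree less than $m_1m_2$
over $K(W_i)$. This contradicts Lemma \ref{charp}.
\end{proof}

The second kind of rigid triple comes from a cyclic group action. Fix $m\geq2$.
For a smooth projective variety $Y$ of dimension $r$, call an $r$-cycle on
$Y\times Y$ \emph{short} if it can be written $Z+Z'$, where
\begin{itemize}
\item $Z$ is effective, contains the diagonal, and has degree at most $m-1$ over
the first factor;
\item $Z'$ is an integral combination of subvarieties, each of which fails to
dominate one of the two factors.
\end{itemize}
In a smooth projective family, short cycles specialize to short cycles.

\begin{lem}\label{cyclic}
Let $k$ be algebraically closed of characteristic zero, and let $r\geq1$. Let
$Y\subset\PP^{r+1}_{k((t))}$ be given by
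\[
s^{m+1}+z^{m+1}+t\,s\,y_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m=0 .
\]
Then $Y$ is smooth, and no short cycle on $Y\times Y$ is rationally equivalent to
zero.
\end{lem}

\begin{proof}
Let $Y_r$ be the hypersurface over $k$ obtained by setting $t=1$. Let $Y_0$ be the
set of $m+1$ points $s^{m+1}+z^{m+1}=0$. Write $y_0=s$. At a singular point of
$Y_r$ we have $z=0$. Let $j$ be the largest index with $y_j\neq0$. The derivative
in $y_j$ forces $j\geq1$ and $y_{j-1}=0$, and then the derivative in $y_{j-1}$ is
nonzero. So $Y_r$ is smooth.

The group $G_r=\mu_{m^r}$ acts on $Y_r$ by $y_j\mapsto\zeta^{(-m)^{r-j}}y_j$. Put
$t=\theta^{m^r}$. The substitutions $y_j\mapsto\theta^{(-1)^jm^{r-j}}y_j$, for
$j\geq1$, identify $Y$ with $Y_r$ over $k((\theta))$, and the Galois group acts
through $G_r$. So a rationally trivial short cycle on $Y\times Y$ specializes to a
$G_r$-invariant, rationally trivial short cycle on $Y_r\times Y_r$. We may now
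assume that $k=\CC$.

Call a class in $H^r(Y_r,\ZZ)$ primitive if it is orthogonal to the powers of the
hyperplane class $h$. We prove by induction on $r\geq 0$ that there is no
$G_r$-invariant short cycle $T$ on $Y_r\times Y_r$ with
\begin{equation}\label{zero}
\int_T\alpha\times\beta\equiv0\pmod m\qquad
\text{for all primitive }\alpha,\beta .
\end{equation}

\emph{1. The case $r=0$.} Here a short cycle means a square matrix of size $m+1$
with nonnegative integer entries, positive diagonal, and row sums at most $m-1$.
Condition \eqref{zero} says that any two rows $v,v'$ satisfy
$v'\equiv v+(c,\dots,c)$ modulo $m$, for some $c$. If $c\not\equiv0,\pm1$, then
$v_j+v'_j\geq2$ for all $j$, against the bound on row sums. If $c\equiv1$, then
$v'$ has at least $m$ nonzero entries, since at most one entry of $v$ equals $m-1$.
This is again impossible, and the case $c\equiv-1$ is symmetric. So all rows are
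equal. Then all entries are positive, which is impossible too.

\emph{2. A cycle on the fixed divisor.} Let $r\geq1$ and let $T$ be given. Let
$i:E\to Y_r$ be the divisor $y_r=0$. It is a copy of $Y_{r-1}$, on which $G_r$ acts
through its quotient $G_{r-1}$. The subgroup $H=\mu_m$ acts only on $y_r$, and
fixes $E$ pointwise.

Delete from $T$ the components contained in $E\times Y_r$ or in $Y_r\times E$, and
call the result $T^\circ$. Write the proper intersection
\[
T^\circ\cdot(E\times Y_r)=T'+T'',
\]
where $T'$ collects the components contained in $E\times E$. The cycle $T'$ is
$G_{r-1}$-invariant. It is also short. Indeed, the construction is linear in $T$.
The part $Z$ gives an effective cycle that contains the diagonal and has degree at
most $m-1$ over $E$. A component of $Z'$ that was not deleted has one projection
equal to a proper subvariety of $Y_r$ not contained in $E$, and such a subvariety
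meets $E$ in dimension at most $r-2$.

It remains to prove \eqref{zero} for $T'$. Let $\alpha,\beta$ be primitive classes
on $E$. Then $\alpha h=\beta h=0$, and $i_*\alpha=i_*\beta=0$ in ordinary
cohomology. Now work in $H$-equivariant cohomology with coefficients $\ZZ/m$.
Linearize $\mathcal O(1)$ so that $H$ acts trivially on its restriction to $E$. The
normal bundle of $E$ has first Chern class $h+u$, where $u$ generates
$H^2(BH,\ZZ/m)\simeq\ZZ/m$. We compute in two ways the class
\[
I=\int_T i_*\alpha\times i_*\beta\ \in H^2(BH,\ZZ/m).
\]

\emph{3. The class $I$ vanishes.} Let $\varpi$ be the fibration over $BH$ with
fibre $Y_r$. The classes $1,h,\dots,h^r$ define a map
$\bigoplus_j\ZZ/m[-2j]\to R\varpi_*\ZZ/m$. Their intersection matrix is triangular
with antidiagonal entries $m+1$, so it is invertible. They therefore split off a
direct summand. Its orthogonal complement is $\mathcal V[-r]$, where $\mathcal V$
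is the local system of primitive classes modulo $m$. The classes $i_*\alpha$ and
$i_*\beta$ lie in this complement, since $\int_{Y_r}i_*\alpha\cdot h^j=\int_E\alpha
h^j=0$, and likewise for $\beta$. The invariant cycle $T$ defines a pairing
$\mathcal V[-r]\otimes\mathcal V[-r]\to\ZZ/m[-2r]$. This is a morphism between
local systems placed in the same degree, and it vanishes on a stalk by
\eqref{zero}. So it is zero, and $I=0$.

\emph{4. The class $I$ computes $T'$.} An invariant cycle $\Gamma$ supported in
$E\times Y_r$ contributes
\[
\int_\Gamma\alpha(h+u)\times i_*\beta=u\int_\Gamma\alpha\times i_*\beta .
\]
The last integral has degree zero, so it can be computed in ordinary cohomology,
where it vanishes. The same holds for cycles in $Y_r\times E$. The projection
formula now gives $I=\int_{T'+T''}\alpha\times i_*\beta$.

The contribution of $T''$ is the integral of $\alpha\times\beta$ over the
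$(r-2)$-cycle $T''\cdot(E\times E)$. It vanishes, because $H$ acts trivially on
$E\times E$ and $\alpha\times\beta$ is an ordinary class of degree $2r-2$. The
contribution of $T'$ is
\[
\int_{T'}\alpha\times\beta(h+u)=u\int_{T'}\alpha\times\beta .
\]
Since $I=0$, the cycle $T'$ satisfies \eqref{zero}. This contradicts the induction
hypothesis.
\end{proof}

Recall Noether's theorem that a smooth plane curve $\Gamma$ of degree $a\geq 3$ has
gonality $a-1$. So $\Gamma^{(e)}\to\operatorname{Pic}^e\Gamma$ is injective for
$e\leq a-2$. For such $e$, every rational map to $\Gamma^{(e)}$ from $\PP^1$, or
from a smooth hypersurface of dimension at least two, is constant.

\begin{prop}\label{rigid2}
Let $n\geq3$ and $d_1\geq d_2\geq3$. Let $X_1\subset\PP^{n+1}$ be the cone
$x_0^{d_1}+x_1^{d_1}+x_2^{d_1}=0$ over the Fermat curve $\Gamma$, and let $X_2$ be
a generic hypersurface of degree $d_2$. Let $Y$ be the closure of the graph of the
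projection $X_1\cap X_2\dto\Gamma$. Then $(Y;X_1,X_2)$ is $(d_2-2)$-rigid.
\end{prop}

\begin{proof}
Put $K=k(\Gamma)$, $m=d_2-1$ and $r=n-2$. The generic fibre of $X_1\dto\Gamma$ is
an open subset of $\PP^{n-1}_K$. The generic fibre $Y_K$ of $Y\to\Gamma$ is a smooth
hypersurface of degree $m+1$ in this projective space. We have $L=k(Y)=K(Y_K)$.

No short cycle on $Y_K\times Y_K$ is rationally trivial. To see this, specialize
$X_2$ to
\[
x_0^{m+1}+z^{m+1}+x_1y_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m=0,
\]
keeping $\Gamma$ constant. Then complete the function field of $\Gamma$ at a zero
of $t=x_1/x_0$. Such a zero is simple, so we obtain the hypersurface of Lemma
\ref{cyclic}.

Suppose that a cycle $z$ of degree $e\leq d_2-2$ containing $\Delta$ is
$R$-equivalent to a negligible cycle $z'$. The image in $\Gamma^{(e)}(L)$ is
constant along the chain, and it contains the tautological point
$\gamma\in\Gamma(K)$. So $z'$ does not extend to $X_2$, since every map
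$X_2\dto\Gamma^{(e)}$ is constant.

Suppose that $z'$ extends to $X_1$, and resolve the resulting map
$\PP^{n-1}_K\dto Y^{(e)}$. All $L$-points of a smooth projective $K$-rational
variety are $R$-equivalent \cite[Proposition 10]{CTS}. So $z'$ is $R$-equivalent to
a cycle defined over $K$. We may therefore assume, in every case, that no point of
$z'$ lies over $\eta_Y$.

In each family of the chain, keep only the components above $\gamma$. This gives a
rational equivalence on $Y_K\times_KL$. It relates an effective cycle of degree at
most $m-1$ containing $\Delta$ to a cycle with no point above $\eta_Y$. Taking
closures in $Y_K\times Y_K$ and using the localization sequence, we obtain a
rationally trivial short cycle, a contradiction.
\end{proof}

We now combine the two rigidity statements.

\begin{theo}\label{key}
Let $\mathcal X$ and $f$ be as in Section 2. Suppose that the special fibre of
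$\mathcal X$ is $X_1\cup X_2$ or $X_1\cup X_2\cup H$, where $X_1,X_2,H$ are generic
of degrees $d_1,d_2,1$. Suppose that \eqref{num} holds. Then:
\begin{itemize}
\item[(i)] $\rul(X_i)\leq\delta_i$ and $\delta_1+\delta_2\leq\delta$;
\item[(ii)] $\delta_1\geq d_1-1$ or $\delta_2\geq d_2-1$.
\end{itemize}
\end{theo}

\begin{proof}
Propositions \ref{rigid1} and \ref{link} give (i). They also give maps
$f_i:X_i\dto D$ to a ruled variety, a divisor $E\subset D$, and a chain in $E$ from
$f_2|_Y$ to $f_1|_Y$ with nodes over $\eta_E$. Here $Y=X_1\cap X_2$.

Suppose that (ii) fails, so that $\deg f_i\leq d_i-2$ for both $i$. The data just
listed are symmetric in the two indices, so we may assume that $d_1\geq d_2$.
Specialize them over a second ring $\mathcal O'$, with fraction field $K'$ and
residue field $k'$, so that $X_1$ becomes the cone $X_1'$ of Proposition
\ref{rigid2} and $X_2$ becomes a generic hypersurface $X_2'$. Denote the families
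by $\mathcal X_1,\mathcal X_2$, and put
$\mathcal Y=\mathcal X_1\cap\mathcal X_2$ and $Y'=X'_1\cap X'_2$. All three
families are smooth over $\mathcal O'$ at $\eta_{Y'}$.

By Proposition \ref{rigid2}, we can apply Lemma \ref{disc} to $\mathcal X_2$ and
$f_2$. We obtain a model $P'$ of $K'(D)$, with $E'\subset D'\subset P'_{k'}$. Let
$f_i':X_i'\dto P'_{k'}$ be the maps induced by the $f_i$. Let $\xi_i$ be the
specialization of $f_i|_Y$ along $\mathcal O_{\mathcal Y,\eta_{Y'}}$. We join
$f_2'|_{Y'}$ to $f_1'|_{Y'}$ by three chains over $k'(Y')$.
\begin{enumerate}
\item Fact (B) for $\mathcal O_{\mathcal X_2,\eta_{Y'}}$, with the curves $X_2'$
and $\mathcal Y$, joins $f_2'|_{Y'}$ to $\xi_2$.
\item The birational map $D\dto P'_{K'}$ is defined at $\eta_E$. Apply (A) to the
closure in $P'$ of the image of $E$. This joins $\xi_2$ to $\xi_1$ inside a subset
of $P'_{k'}$ of dimension at most $n-1$.
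\item Fact (B) for $\mathcal O_{\mathcal X_1,\eta_{Y'}}$ joins $\xi_1$ to
$f_1'|_{Y'}$.
\end{enumerate}
By Lemma \ref{disc}(ii), $D'$ is dominated by $X_1'$ or by a curve of the first or
third chain. In each case we obtain a valuation of $K'(X_1)$ or $K'(X_2)$ above the
valuation of $D'$. Its residue field $M$ is $k'(X_1')$ or $k'(Y')(t)$, so it
contains $k'(\Gamma)$. Moreover
\[
e=[M:k'(D')]\leq\max(\deg f_1,\deg f_2)\leq d_1-2 .
\]
Taking fibres gives a nonconstant map $D'\dto\Gamma^{(e)}$. But $D'$ is dominated
by the smooth hypersurface $X_2'$, so no such map exists.
\end{proof}

\section{Hypersurfaces that have no maps of small degree}

Let $S_e$ be the projective space, over $\overline\QQ$, of hypersurfaces of degree
$e$ in $\PP^{n+1}$, and put $S=S_d$. Suppose that a generic complex hypersurface of
degree $d$ has a dominant map of degree $\delta$ to a ruled variety. By spreading
out and specializing, we find such a map $f:X\dto V\times\PP^1$ for the universal
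hypersurface over a finite extension of $\overline\QQ(S)$.

Let $Z\subset X\times X$ be the closure of the relation $f(x)=f(x')$ over an open
set above which $f$ is finite and \'etale. Using the Hilbert scheme, choose a normal
projective model $T\to S$ of our finite extension over which $Z$ extends to a flat
family.

Let $\tau$ be a geometric point of $T$ with $X_\tau$ reduced, and let $X'$ be a
component of $X_\tau$. In the cycle $[Z_\tau]$, keep the components that map onto
$X'$ under both projections. Let $\delta(X',\tau)$ be the degree of the resulting
cycle over the first factor.

\begin{lem}\label{semi}
\begin{itemize}
\item[(i)] For every discrete valuation of $\overline\QQ(T)$ centred at $\tau$, the
local degree of $f$ along $X'$ is $\delta(X',\tau)$.
\item[(ii)] Let $\tau$ specialize to $\tau_0$, with $X_{\tau_0}$ reduced. If $X''$
is a component of the limit of $X'$, then $\delta(X'',\tau_0)\leq\delta(X',\tau)$.
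\end{itemize}
\end{lem}

\begin{proof}
Use the notation of Section 2. Let $v$ be the valuation of $X'$, and extend it to a
valuation $\bar v$ of an algebraic closure of $K(X)$. The points of $Z$ above the
generic point of the first factor are the $F$-embeddings $\sigma$ of $K(X)$ into
this closure. By flatness, their reductions form the fibre of $[Z_\tau]$ above
$\eta_{X'}$. The point $\sigma$ reduces to a point above $\eta_{X'}$ exactly when
$\bar v\circ\sigma=v$. The number of such $\sigma$ is the local degree. This proves
(i).

The cycle $[Z_{\tau_0}]$ is the specialization of $[Z_\tau]$. A component of it that
maps onto $X''$ under both projections can only come from components that map onto
$X'$ under both projections. The limit of the latter is effective and has degree
$\delta(X',\tau)$ over $X''$. This proves (ii).
\end{proof}

\begin{theo}\label{main}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d\geq2$ and
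dimension $n\geq1$.
\begin{itemize}
\item[(i)] If $n\geq d/2$, then $\rul(X)\geq d-100$.
\item[(ii)] If $n\geq3d$, then $\rul(X)\geq d-25$.
\item[(iii)] In all cases $d-100\leq\irr(X)\leq d-1$.
\end{itemize}
\end{theo}

\begin{proof}
If $d\geq2n+1$, then $\irr(X)=d-1$ by \cite[Theorem C]{BDELU}. So (iii) follows
from (i). Put $g=9$ in case (i) and $g=4$ in case (ii), and put $c=(g+1)^2$.
Suppose that there is a map $f$ as above with
\[
\delta\leq d-c-1 .
\]

\emph{1. Exactly one component is deficient.} Call a pair $(d_1,d_2)$
\emph{admissible} if $d_1+d_2\in\{d-1,d\}$, and if either $d_1,d_2\geq g^2+1$ or
$|d_1-d_2|\leq1$. We check \eqref{num} for such a pair. In both cases
$(m_1-g)(m_2-g)\geq0$. Since $d_i\leq g(m_i+1)$, we get
\[
m_1m_2\geq g(m_1+m_2)-g^2\geq d_1+d_2-2g-g^2\geq d-c>\delta .
\]
Next, $N\geq(n-1)/3$. Hence $gN-n\geq2n-3$ in case (i), and $gN-n\geq(n-4)/3$ in
case (ii). In both cases $gN-n\geq d-3>\delta$. The conditions $N\geq3$ and
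$1\leq m_i\leq N$ follow from $d\geq c+2$ and the lower bound on $n$.

Let $\tau$ be a geometric point of $T$ such that $X_\tau$ is $X_1\cup X_2$ or
$X_1\cup X_2\cup H$, with generic components and with $(d_1,d_2)$ admissible. Call
$X_i$ \emph{deficient} at $\tau$ if $\delta(X_i,\tau)\leq d_i-2$. By Theorem
\ref{key} and Lemma \ref{semi}(i), exactly one of $X_1,X_2$ is deficient. If it is
$X_i$, and $X_j$ is the other one, then
\begin{equation}\label{gap}
1\leq\delta(X_i,\tau)\leq\delta-(d_j-1)\leq d_i+1-c .
\end{equation}
In particular $d_i\geq c$ and $\delta(X_i,\tau)\leq d_i-3$.

\emph{2. Splitting off a hyperplane.} Consider all $\tau$ such that
$X_\tau=X_1\cup X_2$ has generic components of admissible degrees $(a,b)$ and $X_1$
is deficient. Choose one with $a$ minimal. The pair
$(\lfloor d/2\rfloor,\lceil d/2\rceil)$ is admissible, so such points exist and
$a\leq\lceil d/2\rceil$. We have $b\geq a-1\geq c-1\geq g^2+1$. Hence $(a-1,b)$ and
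$(a-1,b+1)$ are admissible.

The scheme $T\times_S(S_a\times S_b)$ is proper over $S_a\times S_b$. So we can
specialize $\tau$ to a point $\tau_0$ at which $X_1$ becomes $X_1'\cup H$, with
$X_1',H,X_2$ generic. By Lemma \ref{semi}(ii) and \eqref{gap}, we have
$\delta(X_1',\tau_0)\leq a-3$. Thus $X_1'$ is deficient at $\tau_0$.

Let $T\to S'\to S$ be the Stein factorization, and let $s$ be the image of $\tau_0$
in $S'$. The geometric fibre $T_s$ is connected. The locus in $T_s$ where $X_1'$ is
deficient is constructible, and it is stable under specialization by Lemma
\ref{semi}(ii). So it is closed. The same holds for $X_2$. By Step 1, these two
closed sets partition $T_s$. The first is not empty. Therefore $X_2$ is deficient at
no point of $T_s$.

\emph{3. Giving the hyperplane to the other component.} The morphism $S'\to S$ is a
finite surjection of normal varieties, so it is universally open. Hence the point
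$(s;X_1',H\cup X_2)$ of $S'\times_S(S_{a-1}\times S_{b+1})$ is a specialization of a
point above the generic point of $S_{a-1}\times S_{b+1}$. Lift the latter to a
point $\tau'$ of $T\times_S(S_{a-1}\times S_{b+1})$. We have
$X_{\tau'}=\widetilde X_1\cup\widetilde X_2$, with generic components of degrees
$a-1$ and $b+1$. By properness, $\tau'$ specializes to a point $\tau_1$ of $T_s$,
with $\widetilde X_2$ specializing to $H\cup X_2$.

By the minimality of $a$, the component $\widetilde X_1$ is not deficient at
$\tau'$. So $\widetilde X_2$ is deficient, and \eqref{gap} gives
$\delta(\widetilde X_2,\tau')\leq b-2$. Lemma \ref{semi}(ii) then gives
$\delta(X_2,\tau_1)\leq b-2$. So $X_2$ is deficient at $\tau_1$, which contradicts
Step 2.
\end{proof}

\noindent{\it Remark.} For $d\geq1376$, one can replace $100$ by $28$. Fix $n$, and
write $\epsilon(d)=d-\rul(X)$ for generic $X$ of degree $d$. Suppose that
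$344\leq d\leq2n$ and $\epsilon(d)\geq4$. Take $g=9$,
$(d_1,d_2)=(\lfloor d/2\rfloor,\lceil d/2\rceil)$ and $\delta=\rul(X)$. Then
$m_i\geq19$, so $m_1m_2>d$, and \eqref{num} holds. Theorem \ref{key} gives
$\epsilon(d)\leq1+\max\{\epsilon(d_1),\epsilon(d_2)\}$. Three halvings bring the
degree below $n/3$, where $\epsilon\leq25$.

\bigskip

\noindent{\bf Examples.} In each case the hypersurface $X$ is very general.
\begin{enumerate}
\item For Fano hypersurfaces of index one, $d=n+1$, we get
$n-99\leq\irr(X)\leq n$. The bounds of \cite{CS,F} have order $\sqrt n$.

\item For fixed $d$, the degree of irrationality stays between $d-25$ and $d-1$ as
$n\to\infty$, although $X$ is unirational for large $n$ \cite{HMP}.

\item If $d\geq27$ and $n\geq3d$, then $X$ is not ruled. If $d\geq28$ and
$n\geq3d$, then $X$ is not birational to a conic bundle, since a conic bundle has a
map of degree two to a ruled variety.

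\item If $n\geq d/2$ and $X\dto V$ is a fibration in curves, then the generic fibre
has gonality at least $d-100$ over $\CC(V)$.

\item For $d\leq26$ the lower bounds of Theorem \ref{main} are empty. In
particular, the theorem does not recover the irrationality of quartics \cite{BBPZ}.
\end{enumerate}

\end{document}
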